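\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\M}{\mathcal{M}}
\newcommand{\q}{\mathfrak{q}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Scattering for NLS with trapping potentials]{Scattering for the defocusing Schr\"odinger equation on the line with multiple Dirac delta potentials and for other trapping potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing nonlinear Schr\"odinger equation on the line with several Dirac delta potentials of positive strengths. These potentials trap waves, and the classical Morawetz identity has no sign for them. We prove that every finite energy solution scatters when the power is mass-critical or supercritical, whatever the size of the data, the strengths and the positions. The result holds for every nonzero nonnegative measure with finite first moment, on the line or on a star graph. For data of finite variance and potentials with finite third moment it extends to all short range powers. In dimension $d\geq3$ we obtain scattering of nonradial solutions for radial nonnegative decaying potentials, from the mass-critical to the energy-critical power. No repulsivity is assumed. The main tool is a Morawetz multiplier built from the zero energy solution of the linear problem.
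\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the long time behaviour of large solutions of the defocusing Schr\"odinger equation in the presence of a potential that traps waves. The model case is the line with several Dirac delta potentials. Throughout, $N(u)=|u|^{p-1}u$ with $p>1$.

We begin with the equation without potential,
\begin{equation}\label{free}
iv_t+\Delta v=N(v),\qquad (t,x)\in\R\times\R^d .
\end{equation}
On the line, its linear part decays like $|t|^{-1/2}$ from $L^1$ to $L^\infty$. Every $H^1(\R)$ solution of \eqref{free} scatters, that is, behaves like a linear solution as $t\to\pm\infty$, if $p>5$ (Nakanishi \cite{Na}) or $p=5$ (Dodson \cite{D1}). Solutions of finite variance scatter in $L^2$ as soon as $p>3$ \cite{TY}, and this range is optimal \cite{Ba}.

Consider now the Hamiltonian
$$H_\alpha=-\partial_x^2+\sum_{j=1}^J\alpha_j\,\delta(x-x_j).$$
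Banica and Ignat \cite{BI} proved that $e^{-itH_\alpha}$ has the free dispersive decay when the strengths $\alpha_j$ are positive, and they treated $\delta$-couplings on trees as well. They deduced Strichartz estimates and global well-posedness in $L^2$ for $p<5$. We refer to \cite{DDL} for infinite arrays of Dirac masses and to \cite{GS} for potentials that are functions.

Linear estimates of this kind give scattering for small data. For large data one needs a monotonicity formula. The formula of Morawetz \cite{Mo} and Lin and Strauss \cite{LS} comes from differentiating $\int m\im(\bar uu_x)$, with $m$ increasing and $m(0)=0$. A potential $V$ contributes $-\int mV'|u|^2$, which is nonnegative when $V$ is repulsive, $x\cdot\nabla V\le0$. Accordingly, large data scattering was proved by Banica and Visciglia \cite{BV} for one Dirac mass and $p>5$, by Lafontaine \cite{La1} for repulsive potentials on the line, and by Hong \cite{Ho} for repulsive potentials in $\R^3$. Lafontaine \cite{La2} also treated a sum of two repulsive potentials in $\R^3$, where the trapping is unstable. For general potentials the known results allow a component that does not scatter. It approaches a compact attractor in the high dimensional radial setting of Tao \cite{T}, and it is weakly localized in the one dimensional result of Soffer and Stewart \cite{SS}.

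Two positive Dirac masses already form a cavity, from which a linear wave escapes only by tunnelling. To our knowledge it was not known, even in this case, whether the nonlinearity can keep part of a large solution inside forever. Our first result shows that it cannot.

\begin{theo}\label{line}
Let $\alpha_1,\dots,\alpha_J>0$ and $x_1,\dots,x_J\in\R$ be arbitrary, and let $p\geq5$. For every $u_0\in H^1(\R)$ there exist $u_\pm\in H^1(\R)$ such that the solution of $iu_t=H_\alpha u+N(u)$, $u(0)=u_0$, satisfies
$$\|u(t)-e^{-itH_\alpha}u_\pm\|_{H^1(\R)}\to0\qquad\text{as }t\to\pm\infty .$$
\end{theo}

The line is a star graph with two edges, and we work in this larger setting. Let $\Gamma$ consist of $n\ge1$ half-lines joined at a vertex $O$, and let $x$ denote the distance to $O$. Let $V$ be a measure on $\Gamma$ such that
\begin{equation}\label{hyp}
V\geq0,\qquad V\neq0,\qquad \int_\Gamma(1+x)\,dV<\infty .
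\end{equation}
Thus $V$ may contain a function, infinitely many Dirac masses, and a $\delta$-coupling at $O$. The operator $H=-\partial_x^2+V$ is defined in \S\ref{prelim}. We consider
\begin{equation}\label{nls}
iu_t=Hu+N(u),\qquad u(0)=u_0\in H^1(\Gamma).
\end{equation}
The main result, of which Theorem \ref{line} is a special case, is the following.

\begin{theo}\label{main}
Assume \eqref{hyp} and $p\geq5$. Every solution of \eqref{nls} satisfies
\begin{equation}\label{L4}
\|u\|_{L^4(\R,L^\infty(\Gamma))}\leq C(V,p,\|u_0\|_{H^1}),
\end{equation}
and there exist $u_\pm\in H^1(\Gamma)$ such that $\|u(t)-e^{-itH}u_\pm\|_{H^1(\Gamma)}\to0$ as $t\to\pm\infty$.
\end{theo}

For localized data we recover the pseudoconformal decay of the free equation, and scattering for all short range powers.

\begin{theo}\label{weighted}
Assume \eqref{hyp} and $\int x^3\,dV<\infty$. Let $p>1$, $\gamma=\max\{0,(5-p)/4\}$, and suppose that $xu_0\in L^2(\Gamma)$. Then the solution of \eqref{nls} satisfies, for $t\geq1$,
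\begin{equation}\label{pc}
\|(x+2it\partial_x)u(t)\|_{L^2}+t\,|u(t,O)|+t\,\|u(t)\|_{L^{p+1}}^{(p+1)/2}\leq Ct^\gamma .
\end{equation}
In particular $\|u(t)\|_{L^\infty}\le Ct^{-1/2}$ if $p\geq5$. If $p>3$, there exist $u_\pm\in L^2(\Gamma)$ such that $\|u(t)-e^{-itH}u_\pm\|_{L^2}\to0$ as $t\to\pm\infty$.
\end{theo}

The method also applies in higher dimensions. The potential has to be radial, but the solution does not.

\begin{theo}\label{radial}
Let $d\geq3$ and $1+\frac4d\leq p\leq1+\frac4{d-2}$. Let $V\in C^1(\R^d)$ be radial and nonnegative, with $|V|+|\nabla V|\leq C\jx^{-2-\delta}$ for some $\delta>0$. For every $u_0\in H^1(\R^d)$ the solution of
\begin{equation}\label{nlsd}
iu_t+\Delta u=Vu+N(u),\qquad u(0)=u_0,
\end{equation}
is global, its Strichartz norms at the $H^1$ level are bounded by $C(V,p,\|u_0\|_{H^1})$, and there exist $u_\pm\in H^1(\R^d)$ such that $\|u(t)-e^{it\Delta}u_\pm\|_{H^1}\to0$ as $t\to\pm\infty$.
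\end{theo}

All these results rest on one inequality. We write $E$ for the conserved energy \eqref{energy}.

\begin{theo}\label{morawetz}
Let $u$ solve \eqref{nls} under the assumption \eqref{hyp}, with any $p>1$, or solve \eqref{nlsd} under the assumptions of Theorem \ref{radial}. Then, on the interval of existence,
\begin{equation}\label{mor}
\iint\jx^{-5}\big(|\nabla u|^2+|u|^2+|u|^{p+1}\big)\,dx\,dt\leq C(V,p)\,\|u_0\|_{L^2}E(u_0)^{1/2}.
\end{equation}
\end{theo}

Let us explain the idea. On a half-line, let $\psi$ be the bounded solution of $\psi''=V\psi$. We use the multipliers
$$m(x)=\frac1{\psi(x)^2}\int_0^x\psi(y)^2h(y)\,dy,\qquad h\geq0 .$$
With this choice the derivative of $V$ disappears from the Morawetz identity, and the leading term becomes $4\int m'\psi^2|(u/\psi)'|^2$. Since $V\geq0$, the function $\psi$ is nonincreasing, so that $m'\geq h$. Hence the linear and the nonlinear terms have the right sign at the same time. The multiplier can grow exponentially across a barrier, and this accounts for the tunnelling time. Once \eqref{mor} is known, the potential acts as a source term of finite size, and $u$ can be compared with solutions of \eqref{free}.

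The substitution $u\mapsto u/\psi$ is classical. For $h=1$, the multiplier is the gradient of a function with constant Laplacian for the weight $\psi^2$, a choice made by Ionescu and Staffilani \cite{IS} on hyperbolic space. Kowalczyk, Martel and Mu\~noz \cite{KMM} combine virial estimates with a factorization of the linear operator, in order to reach a transformed potential that is repulsive. We have not seen the present multiplier used to remove repulsivity. The comparison step follows the perturbative scheme of Tao, Visan and Zhang \cite{TVZ}, with linear estimates in the manner of Rodnianski and Schlag \cite{RS}.

Some sign condition is necessary: if $H$ has a negative eigenvalue, there are standing waves (see \cite{RW}). We do not treat general sign-changing potentials without eigenvalues, trees with more than one branching vertex, dimension two, or nonradial potentials in higher dimensions.

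The plan is the following. In \S\ref{prelim} we define the Hamiltonian and state the results on \eqref{free} that we use. The multiplier is constructed in \S\ref{smain}, where Theorem \ref{main} is proved. Theorems \ref{weighted} and \ref{radial} are proved in \S\ref{sweighted} and \S\ref{sradial}. The two cases of Theorem \ref{morawetz} are obtained in \S\ref{smor} and \S\ref{smord}. The Appendix contains the passage from smooth potentials to measures.

\section{Preliminaries on star graphs and on the free equation}\label{prelim}

Each edge $e$ of $\Gamma$ is identified with $[0,\infty)$, and a function on $\Gamma$ is a family $u=(u_e)$. The space $H^1(\Gamma)$ consists of the functions that are $H^1$ on each edge and continuous at $O$. It is contained in $L^\infty(\Gamma)$. We denote its dual by $H^{-1}$. Under \eqref{hyp} the form
$$\q(u)=\int_\Gamma|u'|^2dx+\int_\Gamma|u|^2dV$$
is closed on $H^1(\Gamma)$, and $H$ is the associated self-adjoint operator. If $V$ is a bounded function, the domain of $H$ consists of the $u\in H^1(\Gamma)$ that are $H^2$ on each edge and satisfy the Kirchhoff condition $\sum_eu_e'(0)=0$. For $n=2$ and $V=\sum\alpha_j\delta_{x_j}$ we obtain $H_\alpha$.

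The group $e^{-itH}$ is uniformly bounded on $H^1$ and on $H^{-1}$. Moreover
\begin{equation}\label{NH1}
\|N(u)\|_{H^1}\leq C\|u\|_{L^\infty}^{p-1}\|u\|_{H^1},
\end{equation}
and $N$ is Lipschitz for the $L^2$ norm on bounded subsets of $H^1$. By the standard theory \cite[Ch.~3]{Ca}, \eqref{nls} has a unique solution $u\in C(\R,H^1(\Gamma))$. It conserves the $L^2$ norm and the energy
\begin{equation}\label{energy}
E(u)=\q(u)+\frac2{p+1}\int|u|^{p+1}.
\end{equation}
Since $V\geq0$, the solution is bounded in $H^1$. On $\R^d$ the energy is given by the same formula, with $\q(u)=\int|\nabla u|^2+V|u|^2$.

For $d\geq3$ and a time interval $I$ we set $Z(I)=L^{(p-1)(d+2)/2}(I\times\R^d)$. We use the following known bounds.

\begin{theo}\label{known}
Let $v$ solve \eqref{free} with $\|v(t_0)\|_{H^1}\leq K$. There is a constant $L=L(K,p,d)$ such that:

(i) if $d=1$ and $p\geq5$, then $\|v\|_{L^4(\R,L^\infty(\R))}\leq L$;

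(ii) if $d\geq3$ and $1+\frac4d\leq p\leq1+\frac4{d-2}$, then $v$ is global and $\|v\|_{Z(\R)}\leq L$.
\end{theo}

Part (i) is due to \cite{Na} for $p>5$ (see also \cite{CGT,PV}) and to \cite{D1} for $p=5$. Part (ii) is due to \cite{D3} at the lower endpoint, to \cite{GV85} between the endpoints (see \cite{TVZ} for the uniform bound), and to \cite{CKSTT,RV,Vi} at the upper endpoint. Some of these papers use other space-time norms, from which the ones above follow by the Strichartz inequality.

\smallskip
\noindent{\bf Convention.} On $\Gamma$, we prove the estimates \eqref{L4}, \eqref{pc} and \eqref{mor} for nonnegative $V\in C_c^\infty(\Gamma\setminus\{O\})$. The constants will depend on $V$ only through
\begin{itemize}
\item an upper bound $A$ for $\int(1+x)V$, or for $\int(1+x)^3V$ in \S\ref{sweighted};
\item a positive lower bound $A_0$ for $\int V$;
\item a function $\tau(R)\geq\int_{x>R}xV$ that tends to $0$ as $R\to\infty$.
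\end{itemize}
By Lemma \ref{approx}, these estimates then hold for measures.

\section{Proof of Theorem \ref{main}}\label{smain}

\subsection{The structure of the multiplier}\label{smult}

In this subsection and the next, $V\geq0$ is a bounded continuous function on $[0,\infty)$ with $\int(1+x)V\leq A$. Iteration of the Volterra equation
$$\phi(x)=1+\int_x^\infty(y-x)V(y)\phi(y)\,dy$$
gives a solution with $1\leq\phi\leq e^A$, $\phi''=V\phi$ and $\phi'(x)=-\int_x^\infty V\phi\leq0$. We set
$$\psi=\frac\phi{\phi(0)},\qquad b=-\frac{\psi'}\psi,\qquad Qf=f'+bf=\psi\Big(\frac f\psi\Big)' .$$
Then
\begin{equation}\label{psi}
e^{-A}\leq\psi\leq1,\qquad V=b^2-b',\qquad 0\leq b(x)\leq\int_x^\infty V,\qquad b(0)\geq e^{-A}\int_0^\infty V .
\end{equation}
Expanding $|Qf|^2$ and integrating by parts, we find for $f\in H^1(0,\infty)$
\begin{equation}\label{factor}
\int_0^\infty|f'|^2+V|f|^2=\int_0^\infty|Qf|^2+b(0)|f(0)|^2 .
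\end{equation}

Let $h\geq0$ be a $C^1$ function with $h$ and $h'$ bounded. We assume that $h$ is integrable or that $V$ has compact support. Define
\begin{equation}\label{defm}
m(x)=\psi(x)^{-2}\int_0^x\psi^2h .
\end{equation}
Then $m$ is $C^2$, the functions $m'$, $m''$, $bm$ and $Vm$ are bounded, and
\begin{equation}\label{mprime}
m(0)=0,\qquad m'(0)=h(0),\qquad m'=h+2bm\geq h .
\end{equation}
The quadratic part of the Morawetz identity will be the form
$$B_m(f)=\int_0^\infty4m'|f'|^2+m''(|f|^2)'+2V\,(m|f|^2)'\,dx .$$

\begin{lemma}\label{identity}
For $m$ given by \eqref{defm} and $f\in H^1(0,\infty)$,
$$B_m(f)=\int_0^\infty4m'|Qf|^2+h'\psi^2\Big(\frac{|f|^2}{\psi^2}\Big)'dx+2b(0)h(0)|f(0)|^2 .$$
\end{lemma}

\begin{proof}
Write $\rho=|f|^2$. We have
$$|f'|^2=|Qf|^2-b\rho'-b^2\rho,\qquad m''=h'+2b'm+2bm',\qquad V=b^2-b' .$$
Hence the integrand of $B_m(f)$, minus $4m'|Qf|^2$, equals
$$(h'-g)\rho'-2m'(b'+b^2)\rho,\qquad\text{where } g=2b(m'-bm).$$
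The formula for $m''$ gives $g'=2m'(b'+b^2)+2bh'$. So the last expression is
$$h'(\rho'+2b\rho)-(g\rho)' .$$
It remains to integrate, using $\rho'+2b\rho=\psi^2(\rho/\psi^2)'$ and $g(0)=2b(0)h(0)$.
\end{proof}

\subsection{A lower bound for $B_m$}

For $\epsilon>0$ we put
$$h_\epsilon(x)=s(x)^{-3},\qquad s(x)=1+\epsilon\int_0^x\psi^{-2},$$
and we call $m_\epsilon$ the multiplier \eqref{defm} associated with $h_\epsilon$. By \eqref{psi}, $s$ is comparable to $\jx$. Thus $m_\epsilon$ is bounded and $m_\epsilon'\geq c\jx^{-3}$, with constants depending only on $A$ and $\epsilon$.

\begin{lemma}\label{lower}
There is $c=c(A,\epsilon)>0$ such that for all $f\in H^1(0,\infty)$
$$B_{m_\epsilon}(f)\geq c\int_0^\infty\jx^{-5}\big(|f'|^2+|f|^2\big)\,dx+\big(2b(0)-4\epsilon\big)|f(0)|^2 .$$
\end{lemma}

\begin{proof}
We regard $w=f/\psi$ as a function of $s\in[1,\infty)$. Its value at $s=1$ is $f(0)$. Lemma \ref{identity}, the inequality $m_\epsilon'\geq h_\epsilon$ and $ds=\epsilon\psi^{-2}dx$ give
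$$B_{m_\epsilon}(f)\geq\epsilon\int_1^\infty4s^{-3}|w_s|^2-3s^{-4}(|w|^2)_s\,ds+2b(0)|f(0)|^2 .$$
Let $I_1=\int_1^\infty s^{-3}|w_s|^2ds$ and $I_0=\int_1^\infty s^{-5}|w|^2ds$. Then
$$\int_1^\infty s^{-4}(|w|^2)_s\,ds=4I_0-|f(0)|^2 .$$
Expanding $\int_1^\infty s^{-3}|w_s-2w/s|^2ds\geq0$, we obtain the Hardy inequality $I_1\geq4I_0-2|f(0)|^2$. The integral in the lower bound for $B_{m_\epsilon}(f)$ is therefore
$$4I_1-12I_0+3|f(0)|^2\geq\tfrac12I_1+2I_0-4|f(0)|^2 .$$
Finally $I_1\geq c\int\jx^{-3}|Qf|^2$, $I_0\geq c\int\jx^{-5}|f|^2$, and $|f'|\leq|Qf|+A|f|$.
\end{proof}

\subsection{The Morawetz estimate on $\Gamma$}\label{smor}

Let $m=(m_e)$ be real and $C^2$ on each edge, with $m$, $m'$, $m''$ bounded. Assume that $m_e(0)=0$ and that $m_e'(0)$ does not depend on $e$. For a solution of \eqref{nls} we set
$$\M(t)=2\int_\Gamma m\im(\bar uu_x)\,dx .$$
Then, in time-integrated form,
\begin{equation}\label{virial}
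\M'(t)=\sum_eB_{m_e}(u_e(t))+c_p\int_\Gamma m'|u|^{p+1},\qquad c_p=2\,\frac{p-1}{p+1}.
\end{equation}
Indeed, if $u$ is regular and $iu_t=Hu+F$, then
$$\M'=2\re\int_\Gamma(-u_{xx}+Vu+F)(2m\bar u_x+m'\bar u).$$
After integration by parts, the terms $-u_{xx}+Vu$ give $\sum_eB_{m_e}(u_e)$ plus the boundary term $\sum_em_e'(0)(|u_e|^2)'(0)$. The latter vanishes by continuity at $O$ and the Kirchhoff condition. For an $H^1$ solution we apply this to $(1+H/j)^{-1}u$, with $F=(1+H/j)^{-1}N(u)$, and let $j\to\infty$. In the limit, $F=N(u)$ contributes $c_p\int m'|u|^{p+1}$.

We now perform the construction of \S\ref{smult} on every edge. By \eqref{psi},
$$\kappa:=\sum_eb_e(0)\geq e^{-A}A_0 .$$
We fix $\epsilon=e^{-A}A_0/(4n)$ and take $m=m_\epsilon$ on each edge. This is allowed in \eqref{virial}, since $m_\epsilon'(0)=1$. Lemma \ref{lower} gives
\begin{equation}\label{sumB}
\sum_eB_{m_\epsilon}(u_e)\geq c\int_\Gamma\jx^{-5}\big(|u_x|^2+|u|^2\big)+\kappa|u(O)|^2 .
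\end{equation}
We also have $m_\epsilon'\geq c\jx^{-3}$ and $|\M(t)|\leq C\|u_0\|_{L^2}E(u_0)^{1/2}$. Integrating \eqref{virial} in time, we obtain Theorem \ref{morawetz} on $\Gamma$.

\subsection{Linear estimates on a half-line}

In one dimension a source in $L^2_{t,x}$, even with compact support in $x$, need not produce a solution bounded in $L^2$. This difficulty disappears with a Dirichlet condition. For functions on $I\times(0,\infty)$ we set
\begin{align*}
\|z\|_{X(I)}&=\|z\|_{L^\infty(I,L^2)}+\|z\|_{L^4(I,L^\infty)}+\sup_{x>0}x^{-1/2}\|z(\cdot,x)\|_{L^2(I)},\\
\|G\|_{Y(I)}&=\int_0^\infty x^{1/2}\|G(\cdot,x)\|_{L^2(I)}\,dx .
\end{align*}

\begin{lemma}\label{linear}
Let $iz_t+z_{xx}=F+G$ on $I\times(0,\infty)$, where $I=[t_0,t_1]$, with the Dirichlet condition at $x=0$. Then, with an absolute constant $C_0$,
$$\|z\|_{X(I)}\leq C_0\big(\|z(t_0)\|_{L^2}+\|F\|_{L^1(I,L^2)}+\|G\|_{Y(I)}\big).$$
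\end{lemma}

\begin{proof}
Let $S(t)$ be the Dirichlet group, which is the free group acting on odd functions. The Strichartz inequality on $\R$ bounds $S(t)f$ in $L^4L^\infty$. If $\tilde f$ is the unitary sine transform of $f$, Plancherel's theorem in $t$ gives
\begin{equation}\label{kato}
\int_\R|S(t)f(x)|^2dt=2\int_0^\infty\frac{\sin^2(kx)}k|\tilde f(k)|^2dk\leq2x\|f\|_{L^2}^2 .
\end{equation}
This handles the initial datum, and also $F$ by Minkowski's inequality.

By Minkowski's inequality again, for $G$ it suffices to consider a point source $g(t)\delta_y$ and to bound the solution in $X$ by $Cy^{1/2}\|g\|_{L^2}$. The dual of \eqref{kato} is
$$\Big\|\int g(t)S(-t)\delta_y\,dt\Big\|_{L^2}\leq(2y)^{1/2}\|g\|_{L^2}.$$
This gives the $L^\infty L^2$ bound. Combined with the Strichartz inequality and the Christ--Kiselev lemma \cite{CK}, which applies since $2<4$, it gives the $L^4L^\infty$ bound.

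Finally, the map from $g$ to the retarded solution at the point $x$ is a Fourier multiplier in time. Up to sign, its symbol is the Dirichlet resolvent kernel
$$k^{-1}\sin\big(k\min(x,y)\big)\,e^{ik\max(x,y)},\qquad\im k\geq0,$$
whose modulus is at most $\min(x,y)\leq(xy)^{1/2}$.
\end{proof}

\subsection{The end of the proof}

Let $p\geq5$. Fix a smooth function $\chi$ with $0\leq\chi\leq1$, equal to $0$ near $x=0$ and to $1$ for $x\geq1$. Fix an edge $e$ and set $z=\chi u_e$. By the conservation laws there is $K$, controlled by $A$, $p$ and $\|u_0\|_{H^1}$, that bounds the $H^1$ norms of $u(t)$ and of the odd extension of $z(t)$ for all $t$. Let $L=L(K)$ be given by Theorem \ref{known}(i).

For $R\geq1$ and an interval $I$ we put
$$\ell(I)^2=\int_I\int_{x\leq R}\big(|u_x|^2+|u|^2\big)\,dx\,dt .$$
The function $z$ satisfies the Dirichlet condition and
$$iz_t+z_{xx}=N(z)+G,\qquad G=\big(\chi N(u_e)-N(\chi u_e)\big)+2\chi'\partial_xu_e+\chi''u_e+Vz .$$
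The first three terms of $G$ are supported in $[0,1]$ and bounded by $C(K)(|u_e|+|\partial_xu_e|)$. We split the last one at $x=R$, and use the Sobolev inequality $\sup_{x\leq R}\|u(\cdot,x)\|_{L^2(I)}\leq C\ell(I)$. This gives
\begin{equation}\label{source}
\|G\|_{Y(I)}\leq C_R\,\ell(I)+\tau(R)\|z\|_{X(I)},
\end{equation}
where $C_R$ depends on $R$, $A$, $K$ and $p$.

We claim that there are $R$ and $\eta>0$ such that, for $I=[t_0,t_1]$,
\begin{equation}\label{claim}
\ell(I)\leq\eta\quad\Longrightarrow\quad\|z\|_{L^4(I,L^\infty)}\leq L+1 .
\end{equation}
By continuity in $t_1$, it is enough to assume both inequalities in \eqref{claim} and to improve $L+1$ to $L+\frac12$. We require $C_0\tau(R)\leq\frac12$ and $C_R\eta\leq1$. Note that $\|z\|_{X(I)}$ is finite, because $|z(t,x)|\leq Kx^{1/2}$. Since $p\geq5$,
$$\|N(z)\|_{L^1(I,L^2)}\leq C(K)\|z\|^4_{L^4(I,L^\infty)}\leq C(K)(L+1)^4 .$$
Lemma \ref{linear} and \eqref{source} now give $\|z\|_{X(I)}\leq C_1$, with $C_1$ depending only on $K$ and $p$. Hence
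$$\|G\|_{Y(I)}\leq C_R\eta+C_1\tau(R).$$

Let $v$ be the solution of \eqref{free} on the line whose value at $t_0$ is the odd extension of $z(t_0)$. It is odd, it is bounded by $C(K)$, and $\|v\|_{L^4L^\infty}\leq L$. For $t\in I$, Lemma \ref{linear} gives
$$\|z-v\|_{X([t_0,t])}\leq C_0\|G\|_{Y(I)}+C(K)\int_{t_0}^t\big(\|z\|_{L^\infty}^4+\|v\|_{L^\infty}^4\big)\|z-v\|_{L^2}\,dt' .$$
By Gronwall's lemma,
$$\|z-v\|_{X(I)}\leq C_2\big(C_R\eta+C_1\tau(R)\big),$$
with $C_2$ depending only on $K$ and $p$. We choose first $R$ large and then $\eta$ small, so that the right hand side is at most $\frac12$. This proves \eqref{claim}.

By \eqref{mor}, $\ell(\R)$ is bounded. So $\R$ is the union of a bounded number of intervals on which $\ell\leq\eta$, and \eqref{claim} bounds $\chi u_e$ in $L^4(\R,L^\infty)$ for every $e$. Near the vertex we have
$$\int_\R\sup_{x\leq1}|u|^4dt\leq CK^2\int_\R\sup_{x\leq1}|u|^2dt\leq CK^2\ell(\R)^2 .$$
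This proves \eqref{L4}, with constants as in the Convention.

Now let $V$ be any measure satisfying \eqref{hyp}. By \eqref{L4}, \eqref{NH1} and $p-1\geq4$, we have $N(u)\in L^1(\R,H^1)$. Therefore
$$u_\pm=u_0-i\int_0^{\pm\infty}e^{itH}N(u(t))\,dt$$
is well defined in $H^1$, and $u(t)-e^{-itH}u_\pm\to0$ in $H^1$. \qed

\section{Proof of Theorem \ref{weighted}}\label{sweighted}

\subsection{A pseudoconformal inequality}

We adapt the identity of Ginibre and Velo \cite{GV79}. Let $V$ be smooth as in the Convention, and let $\epsilon$ be as in \S\ref{smor}. On each edge, let $m$ be the multiplier \eqref{defm} associated with $h=1+2h_\epsilon$. Thus $m=\widetilde m+2m_\epsilon$, where $\widetilde m$ corresponds to $h=1$. Lemma \ref{identity} and \eqref{mprime} give
$$\sum_eB_{\widetilde m}(u_e)\geq4\int_\Gamma|Qu|^2+2\kappa|u(O)|^2 .$$
Adding twice \eqref{sumB} and using \eqref{factor}, we get
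\begin{equation}\label{fourq}
\sum_eB_m(u_e)\geq4\int_\Gamma|Qu|^2+4\kappa|u(O)|^2=4\q(u).
\end{equation}

Let $a(x)=\int_0^xm$. We have $0\leq m\leq Cx$ and $0\leq m'-1\leq C(\jx^{-3}+xb)$. By \eqref{psi}, $\int\jx^2b\leq CA$. Hence $\int\jx(m'-1)\leq C$, and so
\begin{equation}\label{mx}
|m-x|\leq C,\qquad 0\leq m^2-2a=2\int_0^xm(m'-1)\leq C .
\end{equation}
By the usual truncation of the weight, $xu\in C(\R,L^2)$, we have $\frac d{dt}\int a|u|^2=\M$, and \eqref{virial} holds for the present $m$. Define
$$P(t)=2\int_\Gamma a|u|^2-2t\M(t)+4t^2E(u_0)+C_*\|u_0\|_{L^2}^2,$$
where $C_*$ is the last constant in \eqref{mx}. By \eqref{factor} and \eqref{mx},
\begin{equation}\label{Plow}
P(t)\geq\|mu+2itQu\|_{L^2}^2+4\kappa t^2|u(t,O)|^2+\frac{8t^2}{p+1}\int_\Gamma|u|^{p+1}.
\end{equation}
On the other hand \eqref{virial}, \eqref{fourq} and $m'\geq1$ give, for $t>0$,
$$P'(t)=8tE(u_0)-2t\M'(t)\leq\frac{4(5-p)}{p+1}\,t\int_\Gamma|u|^{p+1}.$$
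It follows that $P(1)\leq C$ and $P'\leq2\gamma P/t$. Thus $P(t)\leq Ct^{2\gamma}$ for $t\geq1$.

It remains to replace $m$ by $x$ and $Q$ by $\partial_x$ in \eqref{Plow}. The derivative of $e^{-ia/2t}u/\psi$ has modulus $|mu+2itQu|/(2t\psi)$. Integrating it from the vertex, we find
$$|u(t,x)|\leq Ct^{\gamma-1}\jx^{1/2}.$$
Hence $t\|bu\|_{L^2}\leq Ct^\gamma$. Together with $|m-x|\leq C$, this proves \eqref{pc}. The $L^\infty$ decay follows from
$$\|u\|_{L^\infty}^2\leq t^{-1}\|u\|_{L^2}\|(x+2it\partial_x)u\|_{L^2}.$$

\subsection{The end of the proof}

Now $V$ is a measure. By Theorem \ref{main} we may assume that $3<p<5$, so that $\gamma<\frac12$. By time reversal it suffices to consider $t\to+\infty$. We follow the argument of Tsutsumi and Yajima \cite{TY}.

Let $U(t)$ be the unitary operator $U(t)f(x)=t^{-1/2}e^{ix^2/4t}f(x/t)$ on $L^2(\Gamma)$, and write $u(t)=U(t)w(t)$. Then \eqref{pc} reads
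$$\|w'(t)\|_{L^2}\leq Ct^\gamma,\qquad|w(t,O)|\leq Ct^{\gamma-1/2},\qquad\|w(t)\|_{L^{p+1}}\leq C .$$
Let $\varphi\in H^1(\Gamma)$ have compact support and vanish at $O$. Testing \eqref{nls} against $U(t)\varphi$, we obtain
$$i\frac d{dt}\langle w,\varphi\rangle=t^{-2}\langle w',\varphi'\rangle+t^{-1}\int_\Gamma(w\bar\varphi)(x/t)\,dV(x)+t^{-\frac{p-1}2}\langle N(w),\varphi\rangle .$$
Here $|w(t,x/t)|\leq Ct^{\gamma-1/2}\jx^{1/2}$ and $|\varphi(x/t)|\leq(x/t)^{1/2}\|\varphi'\|_{L^2}$. So the first two terms are at most $Ct^{\gamma-2}\|\varphi'\|_{L^2}$. For $t_2\geq t_1\geq1$ we deduce
$$|\langle w(t_2)-w(t_1),\varphi\rangle|\leq Ct_1^{\gamma-1}\|\varphi'\|_{L^2}+Ct_1^{\frac{3-p}2}\|\varphi\|_{L^{p+1}}.$$
By density this holds for every $\varphi\in H^1(\Gamma)$ that vanishes at $O$. We take $\varphi=w(t_1)-w(t_1,O)(1-x)_+$. Since $\|w(t)\|_{L^2}$ is constant,
$$\|w(t_2)-w(t_1)\|_{L^2}^2=-2\re\langle w(t_2)-w(t_1),w(t_1)\rangle\leq C\big(t_1^{2\gamma-1}+t_1^{\frac{3-p}2}+t_1^{\gamma-\frac12}\big).$$
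Thus $w(t)$ converges in $L^2$.

To conclude we check that $e^{itH}U(t)f$ converges in $L^2$ for every $f\in L^2$. We may assume that $f\in C_c^\infty(\Gamma\setminus\{O\})$. Then
$$(i\partial_t-H)U(t)f=t^{-2}U(t)f''-V\,U(t)f .$$
The $H^{-1}$ norm of this expression is at most $Ct^{-2}+Ct^{-1/2}V(\{x\geq ct\})$, which is integrable on $[1,\infty)$. So $e^{itH}U(t)f$ converges in $H^{-1}$. It is bounded in $H^1$, and hence converges in $L^2$. Consequently $e^{itH}u(t)=e^{itH}U(t)w(t)$ has a limit $u_+$ in $L^2$. \qed

\section{Proof of Theorem \ref{radial}}\label{sradial}

Let $S^0(I)=L^\infty(I,L^2)\cap L^2(I,L^{\frac{2d}{d-2}})$ and $\|u\|_{S^1}=\|u\|_{S^0}+\|\nabla u\|_{S^0}$. Put $q=\frac{2(d+2)}d$ and $s_c=\frac d2-\frac2{p-1}\in[0,1]$. The H\"older and Sobolev inequalities give
\begin{gather}
\|N(u)\|_{L^{q'}W^{1,q'}}\leq C\|u\|_Z^{p-1}\|u\|_{S^1},\qquad\|u\|_Z\leq C\|u\|_{S^0}^{1-s_c}\|u\|_{S^1}^{s_c},\label{hold1}\\
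\|N(u)-N(v)\|_{L^{q'}L^{q'}}\leq C\big(\|u\|_Z+\|v\|_Z\big)^{p-1}\|u-v\|_{S^0}.\label{hold2}
\end{gather}
Multiplication by $V$ is bounded on $H^1$, so the usual local theory applies to \eqref{nlsd} (see \cite[Ch.~4]{Ca} and \cite{TVZ}). There is a unique maximal solution $u\in C(I_{\max},H^1)$ that lies in $S^1$ on compact intervals. It conserves mass and energy, and it is global if $\|u\|_{Z(I_{\max})}<\infty$.

\subsection{The Morawetz estimate in $\R^d$}\label{smord}

We apply \S\ref{smult} to the profile $V(r)$, $r=|x|$, and we take $m=m_\epsilon$ with $\epsilon=1$. Let $W(x)=m(r)x/r$. Since $m(0)=0$ and $m$, $m'$, $m''$ are bounded, both $W$ and $\dv W=m'+(d-1)m/r$ are bounded and Lipschitz. Let $\M=2\int W\cdot\im(\bar u\nabla u)$. As in \S\ref{smor},
\begin{equation}\label{viriald}
\M'=\mathcal B(u)+c_p\int(\dv W)|u|^{p+1},
\end{equation}
where
$$\mathcal B(u)=\int4\re\sum_{j,k}\partial_jW_k\,\partial_j\bar u\,\partial_ku+\nabla\dv W\cdot\nabla|u|^2+2V\dv(W|u|^2).$$
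The regularization by $(1-\Delta/j)^{-1}$ is justified because $N(u)\in L^{q'}_{t,x}$ and $u,\nabla u\in L^q_{t,x}$ on compact time intervals.

We claim that
\begin{equation}\label{Bd}
\mathcal B(u)\geq c\int\jx^{-5}\big(|\nabla u|^2+|u|^2\big),\qquad u\in H^1(\R^d).
\end{equation}
Both sides are continuous on $H^1$, so we may assume that $u\in C_c^\infty(\R^d\setminus\{0\})$. Then
$$\mathcal B(u)=2\re\int(-\Delta u+Vu)\big(2W\cdot\nabla\bar u+(\dv W)\bar u\big).$$
We set $f(r,\omega)=r^{\frac{d-1}2}u(r\omega)$. Under this change, $2W\cdot\nabla+\dv W$ becomes $2m\partial_r+m'$, and $-\Delta$ becomes $-\partial_r^2+r^{-2}\Lambda$, where
$$\Lambda=-\Delta_{\mathbb S^{d-1}}+\tfrac14(d-1)(d-3)\geq0 .$$
An integration by parts in $r$ gives
$$\mathcal B(u)=\int_{\mathbb S^{d-1}}B_m(f(\cdot,\omega))\,d\omega+4\int_0^\infty\frac m{r^3}\,\langle\Lambda f,f\rangle_{L^2(\mathbb S^{d-1})}\,dr .$$
Since $m/r\geq c\langle r\rangle^{-1}$, the second term controls the angular part of $\nabla u$. Since $f(0,\omega)=0$, Lemma \ref{lower} shows that the first term controls $\iint\langle r\rangle^{-5}(|f_r|^2+|f|^2)$. Finally $r^{\frac{d-1}2}u_r=f_r-\frac{d-1}{2r}f$, and $\int_0^1r^{-2}|f|^2dr\leq4\int_0^1|f_r|^2dr$ by Hardy's inequality. This proves \eqref{Bd}.

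As $\dv W\geq m'\geq c\jx^{-3}$ and $W$ is bounded, \eqref{viriald} and \eqref{Bd} yield Theorem \ref{morawetz} in $\R^d$.

\subsection{The end of the proof}

Let $K$ be the bound for $\|u(t)\|_{H^1}$ given by the conservation laws, and let $L=L(K)$ be given by Theorem \ref{known}(ii). Set
$$\ell(I)^2=\int_I\int_{|x|\leq R}\big(|\nabla u|^2+|u|^2\big),\qquad\|G\|_{Y(I)}=\|G\|_{L^2(I,W^{1,\frac{2d}{d+2}})}.$$
By H\"older's inequality,
\begin{equation}\label{sourced}
\|Vu\|_{Y(I)}\leq C_R\,\ell(I)+\tau(R)\|u\|_{S^1(I)},
\end{equation}
where now $\tau(R)=C\||V|+|\nabla V|\|_{L^{d/2}(|x|>R)}$, which tends to $0$.

Let $I=[t_0,t_1]\subset I_{\max}$ satisfy $\ell(I)\leq\eta$ and $\|u\|_{Z(I)}\leq L+1$. We take $\tau(R)$ small and $C_R\eta\leq1$. We divide $I$ into $C(L)$ intervals on which $\|u\|_Z$ is small. The endpoint Strichartz inequality \cite{KT}, \eqref{hold1} and \eqref{sourced} then give $\|u\|_{S^1(I)}\leq C_1$, with $C_1$ independent of $R$ and $\eta$. Hence
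$$\|Vu\|_{Y(I)}\leq\mu:=C_R\eta+C_1\tau(R).$$

Let $v$ solve \eqref{free} with $v(t_0)=u(t_0)$. We claim that $\|u-v\|_{Z(I)}\leq\frac12$ if $\mu$ is small enough in terms of $K$, $p$ and $d$.

Suppose first that $s_c<1$. The same subdivision gives $\|v\|_{S^1(I)}\leq C(K)$ and, by \eqref{hold2}, $\|u-v\|_{S^0(I)}\leq C(K)\mu$. So $\|u-v\|_{Z(I)}\leq C(K)\mu^{1-s_c}$ by \eqref{hold1}.

If $s_c=1$, the claim is the stability theorem of Tao and Visan \cite{TV} (see also \cite[Theorem 3.8]{KV}), in the following form. Given $K$, $L'$ and $\mu'>0$, there is $\mu>0$ with this property. If
$$iu_t+\Delta u=N(u)+G,\quad\|u\|_{L^\infty(I,\dot H^1)}\leq K,\quad\|u\|_{Z(I)}\leq L',\quad\|\nabla G\|_{L^2(I,L^{\frac{2d}{d+2}})}\leq\mu,$$
then the solution $v$ of \eqref{free} with $v(t_0)=u(t_0)$ satisfies $\|u-v\|_{Z(I)}\leq\mu'$.

We choose $R$ and then $\eta$ so that the claim applies. Then $\|u\|_{Z(I)}\leq L+\frac12$. By continuity in $t_1$, the condition $\ell(I)\leq\eta$ alone implies $\|u\|_{Z(I)}\leq L+1$, and therefore $\|u\|_{S^1(I)}\leq C_1$. By \eqref{mor}, $I_{\max}$ is the union of a bounded number of intervals on which $\ell\leq\eta$. Thus $u$ is global and bounded in $S^1(\R)$. By \eqref{hold1} and \eqref{sourced}, $N(u)+Vu$ belongs to $L^{q'}(\R,W^{1,q'})+Y(\R)$. The Strichartz inequality now shows that $e^{-it\Delta}u(t)$ converges in $H^1$ as $t\to\pm\infty$. \qed

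\section{Appendix: Measure potentials}

\begin{lemma}\label{approx}
Let $V$ satisfy \eqref{hyp}. There are nonnegative $V_k\in C_c^\infty(\Gamma\setminus\{O\})$ for which $A$, $A_0$ and $\tau$ in the Convention can be chosen independently of $k$, and which have the following property. If $u_k$ and $u$ are the solutions of \eqref{nls} for $V_k$ and $V$ with the same datum, then for every $t$ we have $u_k(t)\to u(t)$ in $L^2\cap L^\infty$ and weakly in $H^1$. Consequently \eqref{L4}, \eqref{pc} and \eqref{mor} pass from $V_k$ to $V$.
\end{lemma}

\begin{proof}
We assign the possible atom of $V$ at $O$ to one of the edges. Let $\theta\in C_c^\infty(1,2)$ be nonnegative with integral $1$. On each edge we set
$$V_k(x)=\int_{y\leq k}k\,\theta(k(x-y))\,dV(y).$$
Then $\int V_k\to V(\Gamma)>0$. For $j=1,3$ and every $R$,
$$\int_{x>R}(1+x)^jV_k\,dx\leq\int_{y>R-2}(3+y)^j\,dV .$$
This gives the uniform choice of $A$, $A_0$ and $\tau$, after discarding finitely many $k$.

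A product of two $H^1$ functions is bounded and $\frac12$-H\"older continuous. Hence the sesquilinear forms satisfy
$$|\q_k(f,g)-\q(f,g)|\leq C\big(k^{-1/2}V(\Gamma)+V(\{x>k\})\big)\|f\|_{H^1}\|g\|_{H^1}.$$
So $H_k\to H$ in the norm resolvent sense, and $e^{-itH_k}\to e^{-itH}$ strongly on $L^2$, locally uniformly in $t$.

The energies of $u_0$ converge, so the $u_k$ are uniformly bounded in $H^1$, and thus in $L^\infty$. Subtracting the Duhamel formulae, we get for $0\leq t\leq T$
$$\|u_k(t)-u(t)\|_{L^2}\leq o(1)+C\int_0^t\|u_k-u\|_{L^2}\,dt',$$
and similarly for negative times. Gronwall's lemma gives convergence in $L^2$. The other convergences follow from the $H^1$ bound. The three estimates pass to the limit by weak lower semicontinuity and Fatou's lemma.
\end{proof}

\end{document}
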